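\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\me}{\mathcal E}
\newcommand{\md}{\mathcal D}
\newcommand{\bH}{\mathbf H}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dtv}{\mathrm d_{TV}}

\title[Gaussian fluctuations for Coulomb and Riesz gases]{Gaussian fluctuations for generically confined Coulomb and Riesz gases and their applications to plasma oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ particles in $\R^d$ repelling through $K(x)=|x|^{-\alpha}$, $\alpha\in(0,d)$. Their linear statistics are expected to be Gaussian, but for $d\geq3$ this has so far been derived only from unproved hypotheses. We prove the central limit theorem, with the predicted variance, for every $d$, every $\alpha$ and every temperature, outside a small set of confining potentials. At fixed temperature, this set meets a segment of potentials in length $O(N^{\alpha/d-1})$. An exceptional set cannot be avoided if all temperatures are allowed. The proof combines a dimension extension and commutator estimates for the modulated energy with a convexity argument. As applications, we obtain the Gaussian free field for almost every confinement of the three-dimensional Coulomb gas, along a set of $N$ of density one, and a sharp plasmon mode for the quantum electron gas at any density, for most weak external fields.
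\end{abstract}

\maketitle

\section{Introduction}

Our subject is the fluctuation of Coulomb and Riesz gases around their equilibrium measure. Let $d\geq1$ and
\[
K(x)=\frac1{|x|^{\alpha}},\qquad \alpha\in(0,d).
\]
The Coulomb case is $\alpha=d-2$. For a confining potential $V$ and an inverse temperature $\beta=\beta_N>0$, the gas is the probability measure on $(\R^d)^N$ with density proportional to $e^{-\theta H_N}$, where
\[
H_N=\frac12\sum_{i\neq j}K(x_i-x_j)+N\sum_iV(x_i),\qquad \theta=\beta N^{-\alpha/d}.
\]
For fixed $\beta$, the temperature is comparable to the interaction between neighboring particles. We assume the following.

\begin{itemize}
\item[(A)] $V$ is continuous, and there are a bounded, compactly supported probability density $\mu$ and a constant $c$ such that $\zeta:=K\star\mu+V-c$ is nonnegative, vanishes on the support of $\mu$, and satisfies $e^{-\zeta}\in L^1$. The density $\mu$ is smooth and positive in an open set $\Omega$.
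\end{itemize}

We fix an open set $\Omega_0\Subset\Omega$. For $w\in C_c^\infty(\Omega_0;\R^d)$ we put
\[
\nu=\dv w,\qquad \varphi=K\star\nu,\qquad m=\iint K(x-y)\nu(x)\nu(y)\,dxdy,\qquad S=\sum_i\varphi(x_i).
\]
Thus $S$ is the potential generated by the particles, tested against a neutral charge $\nu$. In the Coulomb case every $\varphi\in C_c^\infty(\Omega_0)$ has this form, and $m$ is a fixed multiple of $\int|\nabla\varphi|^2$. The expected result is that $\sqrt\theta(S-\E S)$ is asymptotically Gaussian with variance $m$. In other words, the potential should converge to the Gaussian free field, or to its fractional analogue.

We allow test functions that oscillate at a frequency $\lambda$. Write $u(x)=\int\hat u(k)e^{ik\cdot x}dk$ and $\nn{u}_r=\int(1+|k|/\lambda)^r|\hat u(k)|\,dk$.

\begin{itemize}
\item[(B)] $1\leq\lambda\leq N^{1/d}$, with $\lambda=1$ if $\alpha<d-2$. For a constant $A$, we have $\lambda\nn{w}_{3d+4}\leq A$ and $m\geq A^{-1}\lambda^{\alpha-d}$.
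\end{itemize}

Any fixed $w$ with $\nu\neq0$ satisfies (B) with $\lambda=1$. When $\alpha\geq d-2$, so do the wave packets $\lambda^{-1}\chi(x)\sin(\lambda x_1)e_1$ with $0\neq\chi\in C_c^\infty(\Omega_0)$ and $\lambda$ large. Our small parameters are
\[
\e=(1+\beta^{-1})N^{\frac\alpha d-1},\qquad \sigma=\e\lambda^{d-\alpha}.
\]
Let $\E_t$ and $\Var_t$ refer to the gas with potential $V-t\varphi$. Set
\[
Y_t=\sqrt{\theta/m}\,(S-\E_tS),\qquad \varrho(t)=\Var_t(Y_t)-1 .
\]
We denote by $\dtv(Y,Z)$ the total variation distance between the law of $Y$ and that of a standard Gaussian variable $Z$.

\begin{theorem}\label{thm_main}
Assume (A) and (B). There are $t_0,C>0$, depending only on $d,\alpha,V,\Omega_0,A$, such that the following holds whenever $\sigma\leq1/2$.
\begin{enumerate}
\item[(i)] For every $|t|\leq t_0$, we have $\dtv(Y_t,Z)^2\leq C(\varrho(t)+C\sigma)$.
\item[(ii)] We have
\[
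\int_{-t_0}^{t_0}\Big(|\varrho(t)|+\dtv(Y_t,Z)^2\Big)\,dt\leq C\sigma .
\]
\item[(iii)] Let $\delta>0$. For all $|t|\leq t_0/2$ outside a set of measure at most $C\sigma/\delta$,
\[
\Big|\log\E_te^{uY_t}-\frac{u^2}2\Big|\leq\delta u^2\quad\mbox{for all }|u|\leq\frac{t_0}2N\sqrt{\theta m}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The condition $\sigma\to0$ allows every $\beta\gg N^{\alpha/d-1}$ when $\lambda=1$, with no upper bound on $\beta$. For fixed $\beta$ and $\alpha\geq d-2$, it allows every wavelength that is large compared with the interparticle distance.

The required perturbation is small. Fix $\beta$, let $\lambda=1$, and let $L_N\to\infty$ arbitrarily slowly. By (ii), the central limit theorem holds for all but a vanishing fraction of $|t|\leq L_N\e$. Such a perturbation changes the one-particle energy $NV$ by only $O(L_N)$ times the temperature $1/\theta$.
\end{remark}

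\begin{remark}\label{rmk_limit}
We do not decide whether a \emph{prescribed} potential is exceptional at a \emph{fixed} $\beta$. For a prescribed potential, (i) shows that the variance is asymptotically at least the predicted one, and that the central limit theorem follows from the matching upper bound. If all temperatures are allowed, exceptional potentials do exist, as the next statement shows.
\end{remark}

\begin{proposition}\label{prop_exc}
Let $d\geq3$, $\alpha=d-2$ and $V(x)=|x|^2$. There are $\varphi\in C_c^\infty(\Omega)$ and $\beta_N\to\infty$ such that $\sqrt\theta(S-a_N)$ is not tight for any choice of constants $a_N$.
\end{proposition}

For logarithmic interactions, the central limit theorem is due to Johansson \cite{Joh} in dimension one. In dimension two it was proved in \cite{AHM,RV} for the determinantal temperature and in \cite{BBNY,LS} for all temperatures. Boursier \cite{Bou} treated the Riesz gas on the circle. For the Coulomb gas with $d\geq3$, Serfaty \cite{Ser} obtained it conditionally on a ``no phase transition'' assumption and on an error rate for the free energy that is not known. Peilen and Serfaty \cite{PS} proved it at small mesoscopic scales for super-Coulomb gases with $\alpha$ small enough, which restricts the dimension to $d\leq2$. The recent work \cite{DGR} concerns the mean-field temperature $\theta\sim1/N$ with $\alpha<d/2$, where the limit is different. To our knowledge, Theorem \ref{thm_main} is the first central limit theorem at fixed $\beta$ in dimension $d\geq3$, and the first for $\alpha<d-2$, that involves no unproved hypothesis.

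\subsection{Ideas of the proof}
There are two steps. The first follows Choi and Jung \cite{CJ}, who built on \cite{CS}. They extend $K$ to $K(x,\xi)=|(x,\xi)|^{-\alpha}$ on $\R^d\times\R_+$. Repeated differentiation produces the kernels $|(x,\xi)|^{-\alpha-2\ell}$. These express the modulated energy as an integral over $\xi$, and its derivative along a vector field becomes a commutator. We use the same family of kernels, with $\ell$ large, and cut the $\xi$-integral at the interparticle distance. This bounds the first two derivatives of the energy of point charges with an additive error $N^{1+\alpha/d}$.

Estimates with this error are known for $\alpha\geq d-2$ \cite{RS} and for the first derivative \cite{HRS}; see \cite{NRS} for larger errors. We include a proof because we need the second derivative for all $\alpha$.

For the second step, we move the particles along a vector field and integrate by parts, as in \cite{Joh,LS}. This gives a random variable
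\[
\Gamma=\theta N(S-\mbox{const})+R,\qquad \E[\Gamma g]=\E[\md g],
\]
where $\md$ is the derivative along the field and $R$ is essentially a commutator. If $R$ is nearly constant, Stein's method applies, as in \cite{LLW}; its combination with commutator estimates is announced in \cite{HRS}. The difficulty is that the commutator estimate bounds $R$ by a quantity $N^{\alpha/2d}$ times too large.

We do not try to improve that bound. Instead, we show that the variance of $R$ is the defect in the Bogoliubov--Mermin inequality \cite{Mer} for $S$:
\[
\frac{\Var_tR}{\theta N^2m}=\varrho(t)+O(\sigma).
\]
The variance of $S$ is a multiple of $\frac{d}{dt}\E_tS$, and the crude bound on $R$ is already enough to compute $\E_tS$. Hence the defect has a small integral in $t$. The idea of gaining concentration by averaging the second derivative of a free energy comes from disordered systems \cite{AW,GG}.

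\subsection{Applications: random confinement and the electron gas}

\subsubsection{The Gaussian free field for almost every confinement}
Let $w_j\in C_c^\infty(\Omega_0;\R^d)$, $j\geq1$, have $\nu_j=\dv w_j\neq0$ and satisfy
\[
\sum_j\|w_j\|_{C^r}<\infty\ \mbox{ for all }r,\qquad \sum_j\|\nu_j\|_{L^\infty}\leq\frac12\inf_{\Omega_0}\mu .
\]
Their span may be dense. Define $\varphi_j$ and $S_j$ as above, and let $\tau_j$ be independent and uniform on $[-1,1]$.

\begin{theorem}\label{thm_gff}
Assume (A) and fix $\beta>0$. For almost every $\tau$, there is a set of integers of density one along which the following holds for the gas with potential $V-\sum_j\tau_j\varphi_j$. The family $(\sqrt\theta(S_j-\E S_j))_{j\geq1}$ converges, in the sense of finite-dimensional distributions, to the centered Gaussian family with covariance $\iint K(x-y)\nu_i(x)\nu_j(y)\,dxdy$.
\end{theorem}

\subsubsection{Plasma oscillations of the quantum electron gas}
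Let $d=3$, $\alpha=1$ and $V=\frac{2\pi}3|x|^2$. Then $\mu$ is the indicator function of the ball $\Omega$ of unit volume centered at the origin. For $\kappa>0$, consider
\[
\bH_t=-\frac{\hbar^2}2\sum_i\Delta_i+H_N-tNS,\qquad \hbar^2=\kappa N^{-1/3},
\]
acting on fermions, with or without spin, or on bosons. After dilating by $N^{1/3}$ and dividing by $N^{1/3}$, the operator $\bH_0$ is jellium with unit density and kinetic energy $-\frac\kappa2\Delta$. Varying $\kappa$ is therefore the same as varying the density.

Bohm and Pines \cite{BP} predicted that long density waves oscillate with the plasma energy
\[
E_p=\hbar\sqrt{4\pi N}.
\]
The rigorous results that we know \cite{Ben,CHN} concern effective bosonic Hamiltonians in a mean-field regime. We treat the full Hamiltonian, for every $\kappa$.

Let $\varphi\in C_c^\infty(\Omega_0)$ be such that $w=-\nabla\varphi/4\pi$ satisfies (B). Let $\mathsf k=\lambda N^{-1/3}$ be its wave number in microscopic units, and let $E(t)$ be the lowest eigenvalue of $\bH_t$. Given a normalized ground state $\Psi$, write $\langle\cdot\rangle$ for expectations in $\Psi$ and set
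\[
Y=(mE_p/2)^{-1/2}\big(S-\langle S\rangle\big).
\]

\begin{theorem}\label{thm_qm}
There are $C,\mathsf k_0>0$, depending only on $\kappa,\Omega_0,A$, such that for $\mathsf k\leq\mathsf k_0$ there is a function $\Lambda\geq0$ with
\[
\frac1{2\mathsf k}\int_{-\mathsf k}^{\mathsf k}\Lambda(t)\,dt\leq C\mathsf k
\]
and the following property. For almost every $|t|\leq\mathsf k$ and every normalized ground state $\Psi$ of $\bH_t$,
\[
E_p^{-2}\big\|(\bH_t-E(t)-E_p)Y\Psi\big\|^2+\big(\|Y\Psi\|-1\big)^2+\dtv(Y,Z)^2\leq\Lambda(t).
\]
Here the law of $Y$ is taken under $|\Psi|^2$.
\end{theorem}

Thus, for most values of a field that vanishes with $\mathsf k$, a density wave creates an approximate eigenvector with excitation energy $E_p$. Its zero-point fluctuations are Gaussian. The sum rules used in the proof are classical in physics \cite{Mar,Puff}; what we add is control of their remainders.

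The plan is as follows. Section \ref{sec_mod} contains the deterministic estimates. In Section \ref{sec_clt} we prove Theorem \ref{thm_main} and Proposition \ref{prop_exc}. Section \ref{sec_app} treats the two applications, and an energy bound for the electron gas is deferred to Appendix \ref{app}.

\section{Modulated interaction energy estimates: $\alpha\in(0,d)$}\label{sec_mod}

In this section $\mu$ is a bounded probability density, the points $x_i$ are distinct, and $\lambda$ is as in (B). We set $\eta=N^{-1/d}$ and
\[
f=\sum_i\delta_{x_i}-N\mu,\qquad Q[g]=\iint_{x\neq y}g(x,y)\,df(x)df(y).
\]
The modulated energy and its commutators are
\[
F=Q[K(x-y)],\qquad A_n[v]=Q\big[\nabla^nK(x-y):(v(x)-v(y))^{\otimes n}\big],\quad n=1,2.
\]
Constants may depend on $d,\alpha,\Omega_0$ and $\|\mu\|_{L^\infty}$. We will use the inequalities
\[
\|u\|_{L^\infty}\leq\nn{u}_0,\qquad \nn{uu'}_r\leq\nn{u}_r\nn{u'}_r,\qquad \nn{\nabla u}_{r-1}\leq C\lambda\nn{u}_r .
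\]

\subsection{Dimension extension}
Fix an integer $\ell$ with $\alpha+2\ell>d+2$, and let
\[
G_\xi(x)=c\,\xi^{2\ell}|(x,\xi)|^{-\alpha-2\ell}=\xi^{-\alpha}G(x/\xi),\qquad G:=G_1.
\]
This is a multiple of $\xi^{2\ell}(\xi^{-1}\partial_\xi)^\ell K(x,\xi)$. By homogeneity we can choose $c>0$ so that
\[
K=K_{0,\infty},\qquad\mbox{where }K_{a,b}:=\int_a^bG_\xi\,\frac{d\xi}\xi .
\]
The function $G$ is a positive mixture of Gaussians, so $\hat G>0$. All derivatives of $G$ have two finite moments. Hence, for $j\leq2$ and every $r$,
\begin{equation}\label{G}
|x|^j|\nabla^jG(x)|\leq CG(x),\qquad |\nabla^j\hat G(k)|\leq C_r(1+|k|)^{-r}.
\end{equation}
Moreover,
\begin{equation}\label{Khat}
\hat K_{a,\infty}(k)=|k|^{\alpha-d}\int_{a|k|}^\infty s^{d-\alpha}\hat G(s)\,\frac{ds}s .
\end{equation}
We define a positive version of the modulated energy, and a weight, by
\[
\me=\iint K_{\eta,\infty}(x-y)\,dfdf+\sum_{i\neq j}K_{0,\eta}(x_i-x_j)+N^{1+\alpha/d},\qquad \omega(k)=|k|^{\alpha-d}(1+\eta|k|)^{-2d}.
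\]
All three terms of $\me$ are nonnegative.

\begin{lemma}\label{lem_en}
The following estimates hold.
\begin{itemize}
\item[(i)] $\me\leq F+CN^{1+\alpha/d}$.
\item[(ii)] $\iint_{x\neq y}K_{0,\eta}(x-y)\,d|f|d|f|+\int\omega|\hat f|^2\,dk\leq C\me$.
\item[(iii)] $|\int\psi\,df|\leq C\lambda^{(d-\alpha)/2}\nn{\psi}_{2d}\,\me^{1/2}$ for $\psi\in C_c^\infty(\Omega_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $NK_{\eta,\infty}(0)=CN^{1+\alpha/d}$ and $N^2\|K_{0,\eta}\|_{L^1}=CN^{1+\alpha/d}$. Therefore reinserting the diagonal in the $K_{\eta,\infty}$ part of $F$, and dropping the terms containing $\mu$ from the $K_{0,\eta}$ part, changes $F$ by $O(N^{1+\alpha/d})$. This proves (i) and the first bound in (ii).

For $|k|\leq1/\eta$, \eqref{Khat} gives $\omega\leq C\hat K_{\eta,\infty}$. For $|k|\geq1/\eta$, we have $\omega\leq\eta^{d-\alpha}(1+\eta^2|k|^2)^{-d}$. The last function is the Fourier transform of $\eta^{-\alpha}J(x/\eta)$, where $J$ is a Bessel kernel. Since $J$ is bounded and decays exponentially, $|J|\leq CG$. These frequencies thus contribute at most
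\[
C\iint G_\eta\,d|f|d|f|\leq CN\eta^{-\alpha}+C\iint_{x\neq y}K_{0,\eta}\,d|f|d|f|,
\]
where we used $G_\eta\leq CG_\xi$ for $\xi\in[\eta/2,\eta]$. This proves (ii).

Finally, $\omega^{-1}\leq\lambda^{d-\alpha}(1+|k|/\lambda)^{4d}$. Since $\psi$ is supported in $\Omega_0$,
\[
\int(1+|k|/\lambda)^{4d}|\hat\psi|^2\,dk\leq C\sum_{j\leq2d}\lambda^{-2j}\|\nabla^j\psi\|_{L^2}^2\leq C\nn{\psi}_{2d}^2 .
\]
Now (iii) follows from (ii) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Commutator estimates}

\begin{proposition}\label{prop_comm}
Let $v\in C_c^\infty(\Omega_0;\R^d)$ satisfy $\lambda\nn{v}_{3d+1}\leq B$. Then $|A_1[v]|+|A_2[v]|\leq C_B\,\me$.
\end{proposition}

\begin{proof}
We split $K=K_{0,\eta}+K_{\eta,1/\lambda}+K_{1/\lambda,\infty}$ and call the three contributions to $A_n[v]$ respectively $\mathsf I_1,\mathsf I_2,\mathsf I_3$. The kernels of $\mathsf I_2$ and $\mathsf I_3$ are smooth and vanish on the diagonal, so the diagonal may be reinserted. Put
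\[
\omega_\lambda(k)=(\lambda+|k|)^{\alpha-d}(1+\eta|k|)^{-2d}\leq\omega(k).
\]
Since $\eta\leq1/\lambda$,
\begin{equation}\label{peetre}
\omega_\lambda(k+q)\leq(1+|q|/\lambda)^{3d}\omega_\lambda(k).
\end{equation}

\noindent$\diamond$ (Case A: $\xi<\eta$) By \eqref{G} and $\|\nabla v\|_{L^\infty}\leq CB$, the kernel of $\mathsf I_1$ is bounded by $C_BK_{0,\eta}(x-y)$. Lemma \ref{lem_en} (ii) gives $|\mathsf I_1|\leq C_B\me$.

\medskip
\noindent$\diamond$ (Case B: $\eta<\xi<1/\lambda$) Let $M(k)=(ik)^{\otimes n}\hat K_{\eta,1/\lambda}(k)$. By \eqref{G},
\[
|\nabla^nM(k)|\leq C\int_\eta^{1/\lambda}\xi^{d-\alpha}(1+\xi|k|)^{-3d-1}\frac{d\xi}\xi\leq C\omega_\lambda(k).
\]
We insert $v(x)-v(y)=\int\hat v(q)(e^{iq\cdot x}-e^{iq\cdot y})\,dq$. With $\delta_qM(k)=M(k)-M(k+q)$, this gives
\[
\mathsf I_2=C\int\hat v(q_1)\otimes\cdots\otimes\hat v(q_n):(\delta_{q_1}\cdots\delta_{q_n}M)(k)\,\hat f(k)\,\overline{\hat f(k+q_1+\dots+q_n)}\,dk\,dq_1\cdots dq_n .
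\]
By the mean value theorem and \eqref{peetre}, the finite difference is at most
\[
C\,\omega_\lambda(k)^{1/2}\,\omega_\lambda(k+q_1+\dots+q_n)^{1/2}\prod_j|q_j|(1+|q_j|/\lambda)^{3d}.
\]
The Cauchy--Schwarz inequality in $k$ yields $|\mathsf I_2|\leq CB^n\int\omega|\hat f|^2\leq C_B\me$.

\medskip
\noindent$\diamond$ (Case C: $\xi>1/\lambda$) By \eqref{Khat}, we have $\hat K_{1/\lambda,\infty}(k)\leq C|k|^{\alpha-d}(1+|k|/\lambda)^{-2d-4}$. Expanding $(v(x)-v(y))^{\otimes n}$ and using Plancherel's theorem, we obtain $|\mathsf I_3|\leq C\sum_{j=0}^n(\mathsf J_j\mathsf J_{n-j})^{1/2}$, where
\[
\mathsf J_j=\int|k|^{2j+\alpha-d}(1+|k|/\lambda)^{-2d-4}\big|\widehat{v^{\otimes j}f}(k)\big|^2dk .
\]
Clearly $\mathsf J_0\leq\int\omega|\hat f|^2\leq C\me$. Let $j\in\{1,2\}$. By \eqref{peetre} and Minkowski's inequality,
\[
\int\omega_\lambda\big|\widehat{v^{\otimes j}f}\big|^2\leq C\nn{v}_{3d}^{2j}\int\omega_\lambda|\hat f|^2\leq C_B\lambda^{-2j}\me .
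\]
If $\alpha\geq d-2$, the weight in $\mathsf J_j$ is at most $C\lambda^{2j}\omega_\lambda$, and so $\mathsf J_j\leq C_B\me$. If $\alpha<d-2$, then $\lambda=1$ and the same bound on the weight holds for $|k|\geq1$. For $|k|\leq1$, Lemma \ref{lem_en} (iii) with $\psi=v^{\otimes j}e^{-ik\cdot x}$ gives $|\widehat{v^{\otimes j}f}(k)|^2\leq C_B\me$, and the weight is integrable there. This completes the proof.
\end{proof}

\subsection{Derivatives along a vector field}
Suppose now that $\mu$ is smooth in $\Omega$. For $v\in C_c^\infty(\Omega_0;\R^d)$, define
\[
\md=\sum_iv(x_i)\cdot\nabla_{x_i},\qquad \nu_v=-\dv(\mu v),\qquad \varphi_v=K\star\nu_v,\qquad m_v=\int\varphi_v\nu_v\,dx,\qquad X_v=\int\varphi_v\,df.
\]

\begin{lemma}\label{lem_der}
We have
\begin{align}
\md F&=2NX_v+A_1[v],\label{D1}\\
\md X_v&=Nm_v+\int v\cdot\nabla\varphi_v\,df,\label{D2}\\
\md A_1[v]&=A_2[v]+A_1[v\cdot\nabla v]+2N\int\big(v\cdot\nabla\varphi_v-K\star\dv(v\nu_v)\big)\,df.\label{D3}
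\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{D2} follows from $\int v\cdot\nabla\varphi_v\,\mu\,dx=m_v$.

Let $g$ be either $K(x-y)$ or $\nabla K(x-y)\cdot(v(x)-v(y))$, and let $\Phi_s$ be the flow of $v$. Push both the points and $\mu$ forward by $\Phi_s$. This replaces $Q[g]$ by $Q[g(\Phi_s(x),\Phi_s(y))]$. The density $(\Phi_s)_\#\mu-\mu$ is smooth and compactly supported in $\Omega_0$, and its derivative at $s=0$ is $\nu_v$. Differentiating at $s=0$ therefore gives
\[
\md Q[g]-2N\iint g(x,y)\nu_v(y)\,dy\,df(x)=Q\big[(v(x)\cdot\nabla_x+v(y)\cdot\nabla_y)g\big].
\]
The differentiation is justified because $g\circ(\Phi_s,\Phi_s)$ and its $s$-derivative are $O(|x-y|^{-\alpha})$.

For the first kernel this is \eqref{D1}. For the second, $\int g(\cdot,y)\nu_v(y)\,dy=v\cdot\nabla\varphi_v-K\star\dv(v\nu_v)$, as one sees by approximating $K$ with $K_{a,\infty}$. This gives \eqref{D3}.
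\end{proof}

\section{Gaussian fluctuations: proof of Theorem \ref{thm_main}}\label{sec_clt}

\subsection{A priori estimates}
Let $\mu_t=\mu+t\nu$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega_0$, and put $b=\chi/\mu$. By (B), $\nn{\nu b}_{3d+3}\leq C$. We choose $t_0$ so that $t_0\nn{\nu b}_{3d+3}\leq1/2$ for all $w$ satisfying (B). For $|t|\leq t_0$ we then have $\mu/2\leq\mu_t\leq3\mu/2$. The function $b_t=b\sum_{j\geq0}(-t\nu b)^j$ equals $1/\mu_t$ on $\Omega_0$ and satisfies
\begin{equation}\label{bt}
\nn{b_t}_{3d+3}\leq C.
\end{equation}
Since $K\star\mu_t+V-t\varphi=K\star\mu+V$, the potential $V-t\varphi$ satisfies (A) with density $\mu_t$ and the same $\zeta$.

From now on we apply Section \ref{sec_mod} with $\mu_t$ in place of $\mu$. Up to an additive constant, the Hamiltonian is
\[
W=\frac12F+N\sum_i\zeta(x_i),
\]
and $\md W=\frac12\md F$ because $\zeta=0$ in $\Omega$.

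We call $w'\in C_c^\infty(\Omega_0;\R^d)$ \emph{tame} if $\lambda\nn{w'}_{3d+1}\leq C$, for a constant $C$ with the dependence allowed in Theorem \ref{thm_main}. By \eqref{bt}, $w'/\mu_t$ is then tame as well. If $w'$ and $v'$ are tame, we claim that
\begin{equation}\label{lin}
\Big|\int v'\cdot\nabla(K\star\dv w')\,df\Big|\leq C\lambda^{(\alpha-d)/2}\me^{1/2}\leq C(m\me)^{1/2}.
\end{equation}
Indeed, the Fourier transform of $\nabla K\star\dv w'$ is bounded by $C|k|^{2+\alpha-d}|\hat w'|$. Hence $\nn{\nabla K\star\dv w'}_{2d}\leq C\lambda^{1+\alpha-d}$. This is immediate if $\alpha\geq d-2$. Otherwise $\lambda=1$, and near $k=0$ we use that $\hat w'$ is bounded. Lemma \ref{lem_en} (iii) and (B) now give \eqref{lin}.

For a field $v'\in C_c^\infty(\Omega_0;\R^d)$ with associated derivative $\md$, let $\Gamma=\theta\md W-\sum_i\dv v'(x_i)$. Integration by parts gives
\begin{equation}\label{ibp}
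\E_t[\Gamma g]=\E_t[\md g].
\end{equation}
This holds for every $g$ that is $C^1$ off the diagonals and, together with $\md g$, is bounded by a polynomial in the variables $|x_i-x_j|^{-1}$. There are no boundary terms, because the Gibbs density vanishes to infinite order on the diagonals.

\begin{lemma}\label{lem_apr}
For $|t|\leq t_0$ and every tame $w'$,
\[
\E_t\me\leq CN^2\e,\qquad \Big|\E_t\int K\star\dv w'\,df\Big|\leq CN\e .
\]
\end{lemma}

\begin{proof}
Let $\mathcal Z(\theta)=\int e^{-\theta W}dx$. The mean of $W$ under $\mu_t^{\otimes N}$ is $-\frac N2\iint K\,d\mu_td\mu_t\leq0$. Jensen's inequality thus gives $\log\mathcal Z(\theta)\geq-N\int\mu_t\log\mu_t\geq-CN$.

On the other hand, $F\geq-CN^{1+\alpha/d}$ by Lemma \ref{lem_en} (i), and $\theta N\geq1/\e\geq2$. Hence $\mathcal Z(\theta/2)\leq e^{C\beta N}(\int e^{-\zeta})^N$. It follows that
\[
\frac\theta2\E_tW\leq\log\E_te^{\theta W/2}=\log\frac{\mathcal Z(\theta/2)}{\mathcal Z(\theta)}\leq C(1+\beta)N .
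\]
This is $\E_tW\leq CN^2\e$, and Lemma \ref{lem_en} (i) gives the first estimate.

For the second, take $v'=-w'/\mu_t$, so that $\nu_{v'}=\dv w'$. By \eqref{D1} and \eqref{ibp} with $g=1$,
\[
\theta N\,\E_tX_{v'}=-\frac\theta2\E_tA_1[v']+\E_t\sum_i\dv v'(x_i).
\]
By Proposition \ref{prop_comm}, the right hand side is $O(\theta N^2\e+N)$. Since $1/\theta\leq N\e$, the result follows.
\end{proof}

\subsection{The variance of the commutator}
We now take $v=-w/\mu_t$. Then $\nu_v=\nu$, $\varphi_v=\varphi$, $m_v=m$, and $X:=X_v=S-N\int\varphi\mu_t$. By \eqref{D1},
\begin{equation}\label{R}
\Gamma=\theta NX+R,\qquad R:=\frac\theta2A_1[v]-\sum_i\dv v(x_i).
\end{equation}
Set $D(t)=\Var_t(R)/(\theta N^2)$.

\begin{proposition}\label{prop_var}
For $|t|\leq t_0$, we have
\begin{equation}\label{var1}
|D(t)-m\varrho(t)|\leq C\e,\qquad \dtv(Y_t,Z)^2\leq C\Big(\frac{D(t)}m+\sigma\Big).
\end{equation}
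Moreover,
\begin{equation}\label{var2}
\int_{-t_0}^{t_0}D(t)\,dt\leq C\e .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{ibp}, we have $\E_t\Gamma=0$, $\E_t\Gamma^2=\E_t\md\Gamma$ and $\E_t[\Gamma X]=\E_t\md X$. Expanding the variance of $R=\Gamma-\theta NX$ gives
\[
\Var_tR=\theta^2N^2\Var_tX+\E_t\big[\md R-\theta N\md X\big].
\]
We insert \eqref{D2} and \eqref{D3}. The terms containing $v\cdot\nabla\varphi$ cancel, and
\[
\md R-\theta N\md X=-\theta N^2m+\frac\theta2\big(A_2[v]+A_1[v\cdot\nabla v]\big)-\theta N\int K\star\dv(v\nu)\,df-\sum_i(v\cdot\nabla\dv v)(x_i).
\]
By (B) and \eqref{bt}, the fields $v$, $v\cdot\nabla v$ and $v\nu$ are tame, and $\|v\cdot\nabla\dv v\|_{L^\infty}\leq C$. By Proposition \ref{prop_comm} and Lemma \ref{lem_apr}, every term after the first has expectation $O(\theta N^2\e)$. Thus $D=\theta\Var_tS-m+O(\e)$, which is the first estimate in \eqref{var1}.

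Next we use Stein's lemma \cite[Theorem 3.3.1]{NP}. It implies that for any real random variable $Y$,
\begin{equation}\label{stein}
\dtv(Y,Z)\leq\sup\big\{|\E[Yh(Y)-h'(Y)]|:\ h\in C^1,\ \|h\|_{L^\infty}\leq2,\ \|h'\|_{L^\infty}\leq2\big\}.
\end{equation}
By \eqref{R}, $N\sqrt{\theta m}\,Y_t=\Gamma-(R-\E_tR)$. Therefore \eqref{ibp} gives
\[
\E_t[Y_th(Y_t)]=\E_t\Big[h'(Y_t)\frac{\md X}{Nm}\Big]-\frac{\E_t[(R-\E_tR)h(Y_t)]}{N\sqrt{\theta m}} .
\]
The last term is at most $2\sqrt{D/m}$ in absolute value. By \eqref{D2}, \eqref{lin} and Lemma \ref{lem_apr},
\[
\E_t\Big|\frac{\md X}{Nm}-1\Big|\leq C\sqrt{\e/m}\leq C\sqrt\sigma .
\]
This proves the second estimate in \eqref{var1}.

Finally, the Gibbs density depends on $t$ through the factor $e^{\theta NtS}$, so $\frac d{dt}\E_tS=\theta N\Var_tS$. Since $\E_tS=N\int\varphi\mu+Ntm+\E_tX$, we obtain
\[
\int_{-t_0}^{t_0}m\varrho(t)\,dt=\frac1N\Big[\E_tX\Big]_{t=-t_0}^{t=t_0}=O(\e)
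\]
by Lemma \ref{lem_apr}. Together with \eqref{var1}, this gives \eqref{var2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By (B), $\e/m\leq A\sigma$. Hence (i) follows from \eqref{var1}. Since $D\geq0$, we also have $|\varrho|\leq D/m+C\sigma$, and (ii) follows from \eqref{var1} and \eqref{var2}.

For (iii), let $h=u/(N\sqrt{\theta m})$, so that $|h|\leq t_0/2$ and $uY_t=\theta Nh(S-\E_tS)$. As a function of $h$, the quantity $\log\E_te^{uY_t}$ vanishes to second order at $0$. Its second derivative is $\theta N^2m(1+\varrho(t+h))$. Thus
\[
\Big|\log\E_te^{uY_t}-\frac{u^2}2\Big|=\theta N^2m\Big|\int_0^h(h-s)\varrho(t+s)\,ds\Big|\leq2u^2\varrho^*(t),
\]
where $\varrho^*$ is the centered Hardy--Littlewood maximal function of $\varrho\mathbf 1_{[-t_0,t_0]}$. The weak type $(1,1)$ inequality and (ii) complete the proof.
\end{proof}

\subsection{An exceptional potential}

\begin{proof}[Proof of Proposition \ref{prop_exc}]
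Here $\Omega$ is a ball centered at the origin. Let $\Omega_0$ be a smaller concentric ball. For each $N$, choose a sequence $\beta\to\infty$ along which the Gibbs measure converges weakly. Its limit $P_N$ is invariant under rotations and is supported on minimizers of $H_N$.

A minimizer has $W\leq0$, and hence $\me\leq CN^{1+\alpha/d}$. By Lemma \ref{lem_en} (iii), it has a nonzero point in $\Omega_0$ when $N$ is large. Rotation invariance then shows that two independent samples of $P_N$ almost surely have different restrictions to $\Omega_0$.

Let $(\psi_j)\subset C_c^\infty(\Omega_0)$ be dense in $C_0(\Omega_0)$. Put $\varphi=\sum_jc_j\tau_j\psi_j$, with $\tau_j$ independent and uniform on $[-1,1]$. We take $c_j>0$ so small that the series converges in $C^\infty$. Two fixed configurations with different restrictions to $\Omega_0$ are distinguished by some $\psi_j$. They therefore give the same value of $S$ with probability zero in $\tau$. By Fubini's theorem, we can fix $\tau$ so that the law of $S$ under $P_N$ has no atoms for all large $N$.

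For such $N$, the probability $\sup_a\mathbb P(|S-a|\leq N\theta^{-1/2})$ tends to zero along the chosen sequence of $\beta$. We choose $\beta_N\geq N$ so that it is at most $1/N$.
\end{proof}

\section{Applications: random confinement and plasma oscillations}\label{sec_app}

\subsection{The Gaussian free field for almost every confinement}

\begin{proof}[Proof of Theorem \ref{thm_gff}]
We take $\lambda=1$. The potential $V-\sum_j\tau_j\varphi_j$ satisfies (A) with the same $\zeta$ and with density $\mu_\tau=\mu+\sum_j\tau_j\nu_j\geq\mu/2$. In Section \ref{sec_clt} the potential entered only through $\int e^{-\zeta}$, $\|\mu\|_{L^\infty}$ and $\nn{\chi/\mu}_{3d+3}$. All constants are therefore uniform in $\tau$.

Let $D_{N,j}(\tau)$ be the quantity $D$ for the field $w_j$ and this potential. We freeze the other coordinates, cover $[-1,1]$ by finitely many short intervals, and apply \eqref{var2} in the variable $\tau_j$. This gives $\int D_{N,j}\,d\tau\leq C_j\e$, where $d\tau$ is the law of $\tau$. Hence $U_N=\sum_j2^{-j}C_j^{-1}D_{N,j}$ has mean at most $CN^{\alpha/d-1}$, and $\sum_NU_N/N<\infty$ almost surely. By Kronecker's lemma, the Ces\`aro means of $U_N\geq0$ tend to zero. Consequently $U_N\to0$ along a set of density one.

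For a fixed potential, the variable $R$ in \eqref{R} is linear in $w$. For a finite combination $w=\sum a_jw_j$ we thus have $D^{1/2}\leq\sum|a_j|D_{N,j}^{1/2}$, which tends to zero along that set. By \eqref{var1}, $\sqrt\theta\sum a_j(S_j-\E S_j)$ converges to a centered Gaussian variable with variance $m$. If $m=0$, this variable is identically zero. The Cram\'er--Wold theorem concludes the proof.
\end{proof}

\subsection{Plasma oscillations of the electron gas}
In this subsection we set $\e=N^{-2/3}$, so that $\e\lambda^2=\mathsf k^2$ and $\e/m\leq A\mathsf k^2$. We also have $\nu=-\Delta\varphi/4\pi$ and $4\pi m=\int|\nabla\varphi|^2$. We take $\mathsf k_0\leq\min(t_0,1)$, and we write $T=-\frac{\hbar^2}2\sum_i\Delta_i$.

\begin{lemma}\label{lem_gs}
For $|t|\leq t_0$, every normalized ground state of $\bH_t$ satisfies $\langle T\rangle+\langle\me\rangle\leq CN^2\e$.
\end{lemma}

The proof is a standard trial state computation, and is given in Appendix \ref{app}.

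\begin{proof}[Proof of Theorem \ref{thm_qm}]
Let $|t|\leq\mathsf k$, let $\Psi$ be a normalized ground state, and put $L=\bH_t-E(t)\geq0$ and $\Xi=(S-\langle S\rangle)\Psi$. Let $\pi_\Xi$ be the spectral measure of $L$ in the vector $\Xi$, with moments $M_j=\int s^j\,d\pi_\Xi(s)$. We estimate $M_1$, $M_3$ and $M_{-1}$.

\medskip
\noindent$\diamond$ (Step 1: transport of the ground state) Let $v$ be a tame field with flow $\Phi_s$ and Jacobian $J_s=\det\nabla\Phi_s$. Define a unitary group by
\[
(U_s\Psi)(\Phi_s(x_1),\dots,\Phi_s(x_N))=\Psi(x)\prod_iJ_s(x_i)^{-1/2}.
\]
It preserves the statistics and the form domain. Up to a constant, the energy $e(s)$ of $U_s\Psi$ is $T(s)+\langle W\circ\Phi_s\rangle$, where
\[
T(s)=\frac{\hbar^2}2\sum_i\int\Big|\nabla\Phi_s(x_i)^{-\top}\Big(\nabla_i\Psi-\frac12\Psi\nabla\log J_s(x_i)\Big)\Big|^2dx .
\]
Since $\|\nabla^jv\|_{L^\infty}\leq C\lambda^{j-1}$ for $j\leq3$, Lemma \ref{lem_gs} gives
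\[
|T'(0)|+|T''(0)|\leq C\big(\langle T\rangle+\hbar^2N\lambda^2\big)\leq CN^2\e .
\]
The function $e$ is minimal at $s=0$, so $e'(0)=0$. We apply this with $v=-w'/\mu_t$. By \eqref{D1} and Proposition \ref{prop_comm},
\begin{equation}\label{qmean}
\Big|\Big\langle\int K\star\dv w'\,df\Big\rangle\Big|\leq CN\e\quad\mbox{for every tame }w'.
\end{equation}

\noindent$\diamond$ (Step 2: the first moment) By \eqref{lin} with $v'=\nabla\varphi$ and $w'=w$, and since $\mu_t=1+O(t)$ in $\Omega_0$,
\begin{equation}\label{grad}
\Big\langle\Big|\frac1{4\pi Nm}\sum_i|\nabla\varphi(x_i)|^2-1\Big|\Big\rangle\leq C\mathsf k .
\end{equation}
Hence
\[
M_1=\frac{\hbar^2}2\Big\langle\sum_i|\nabla\varphi(x_i)|^2\Big\rangle=\frac{mE_p^2}2\big(1+O(\mathsf k)\big).
\]

\noindent$\diamond$ (Step 3: the third moment) Take $v=\nabla\varphi$. Then
\[
L\Xi=[\bH_t,S]\Psi=-\hbar^2\Big(\md+\frac12\sum_i\Delta\varphi(x_i)\Big)\Psi=\hbar^2\partial_sU_s\Psi\big|_{s=0},
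\]
where the derivative exists in $L^2$. Since $\|L^{1/2}(U_s\Psi-\Psi)\|^2=e(s)-e(0)$, the lower semicontinuity of the form of $L$ gives $M_3\leq\frac12\hbar^4e''(0)$. By Lemma \ref{lem_der},
\[
\md^2W=N^2m_v+2N\int v\cdot\nabla\varphi_v\,df-N\int K\star\dv(v\nu_v)\,df+\frac12\big(A_2[v]+A_1[v\cdot\nabla v]\big).
\]
The fields $v$, $\mu_tv$, $v\nu_v$ and $v\cdot\nabla v$ are tame. Thus \eqref{lin}, \eqref{qmean} and Proposition \ref{prop_comm} yield
\[
e''(0)=T''(0)+\langle\md^2W\rangle=N^2m_v+O(N^2m\mathsf k).
\]
Moreover, $\nu_v=4\pi\nu-t\dv(\nu\nabla\varphi)$. The Coulomb energy $\iint K\,gg$ of $g=\dv(\nu\nabla\varphi)$ is at most $4\pi\|\nu\nabla\varphi\|_{L^2}^2\leq Cm$. Hence $m_v=(4\pi)^2m(1+O(\mathsf k))$, and
\[
M_3\leq\frac{mE_p^4}2(1+C\mathsf k).
\]

\noindent$\diamond$ (Step 4: the inverse moment) The function $E$ is concave, so it has a second order Taylor expansion at almost every $t$. Fix such a $t$. For $\psi$ in the form domain, the trial state $\Psi+hN\psi$ gives
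\[
E(t+h)\leq E(t)-hN\langle S\rangle+h^2N^2\big(\langle\psi,L\psi\rangle-2\operatorname{Re}\langle\psi,\Xi\rangle\big)+O(h^3)
\]
for both signs of $h$. It follows that $E'(t)=-N\langle S\rangle$. Minimizing over $\psi$, we also get $M_{-1}\leq-E''(t)/(2N^2)$. By \eqref{qmean},
\[
-E'(t)=N^2\int\varphi\mu+N^2tm+O(N^2\e).
\]
Since $E'$ is nonincreasing, we conclude that
\begin{equation}\label{conc}
\frac1{2\mathsf k}\int_{-\mathsf k}^{\mathsf k}\frac{-E''(t)}{N^2m}\,dt\leq1+\frac{C\e}{m\mathsf k}\leq1+C\mathsf k .
\end{equation}

\noindent$\diamond$ (Step 5: conclusion) We apply the inequality $4(x-1)^2\leq(x^2-1)^2/x$ with $x=s/E_p$. Steps 2--4 give
\[
\frac4{E_p^2}\|(L-E_p)Y\Psi\|^2\leq\frac2m\Big(\frac{M_3}{E_p^4}-\frac{2M_1}{E_p^2}+M_{-1}\Big)\leq\frac{-E''(t)}{N^2m}-1+C\mathsf k=:\Lambda_0(t).
\]
In particular $\Lambda_0\geq0$, and by \eqref{conc} its average over $|t|\leq\mathsf k$ is at most $C\mathsf k$.

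By Step 2, $\langle Y\Psi,LY\Psi\rangle=E_p(1+O(\mathsf k))$. Therefore $|\|Y\Psi\|^2-1|\leq\|Y\Psi\|\Lambda_0^{1/2}+C\mathsf k$, and so $|\|Y\Psi\|-1|\leq\Lambda_0^{1/2}+C\mathsf k$.

Finally, let $h$ be as in \eqref{stein}. Since $L\Psi=0$,
\begin{align*}
\langle Yh(Y)\rangle&=\frac1{E_p}\operatorname{Re}\langle h(Y)\Psi,LY\Psi\rangle+O(\Lambda_0^{1/2})\\
&=\frac{\hbar^2}{2E_p}\big\langle h'(Y)|\nabla Y|^2\big\rangle+O(\Lambda_0^{1/2})
=\Big\langle h'(Y)\frac{\sum_i|\nabla\varphi(x_i)|^2}{4\pi Nm}\Big\rangle+O(\Lambda_0^{1/2}).
\end{align*}
By \eqref{grad} and \eqref{stein}, $\dtv(Y,Z)\leq C(\Lambda_0^{1/2}+\mathsf k)$. The theorem follows with $\Lambda=C(\Lambda_0+\mathsf k^2)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_gs}}\label{app}

By Lemma \ref{lem_en} (i), it suffices to show that the lowest eigenvalue of $T+W$ is at most $CN^{4/3}$. This eigenvalue is largest for spinless fermions, so we consider that case.

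We use Lieb's variational principle \cite{Lieb}. For a nonnegative pair interaction and an operator $0\leq\gamma\leq1$ with trace $N$, it bounds the ground state energy by the Hartree--Fock energy of $\gamma$. Dropping the exchange term, which is nonpositive, and writing $\rho$ for the density of $\gamma$, we get the upper bound
\[
\frac{\hbar^2}2\operatorname{Tr}(-\Delta\gamma)+\frac12\iint K(x-y)(\rho-N\mu_t)(x)(\rho-N\mu_t)(y)\,dxdy+N\int\zeta\rho\,dx .
\]
Let $g$ be a real radial function with $\|g\|_{L^2}=1$, supported in the ball of radius $\eta=N^{-1/3}$, with $\|\nabla g\|_{L^2}\leq C/\eta$. Put $g_{y,p}(x)=e^{ip\cdot x}g(x-y)$ and
\[
\gamma=(2\pi)^{-3}\iint_{|p|^3\leq6\pi^2N\mu_t(y)}|g_{y,p}\rangle\langle g_{y,p}|\,dydp .
\]
Then $0\leq\gamma\leq1$, $\rho=N\mu_t\star g^2$, and $\operatorname{Tr}(-\Delta\gamma)\leq CN^{5/3}$. The first term is therefore $O(N^{4/3})$.

Convolution with $g^2$ is a Fourier multiplier that differs from $1$ by at most $\eta|k|$. Hence the second term is at most $CN^2\eta^2\|\mu_t\|_{L^2}^2\leq CN^{4/3}$. Since $\zeta\leq C\operatorname{dist}(\cdot,\Omega)^2$, the third term is at most $CN^2\eta^2=CN^{4/3}$. \qed

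\end{document}
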